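\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Lb}{\underline{L}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dd}{\mathfrak{d}}
\title[Universal length scales for one-bubble solutions]{Universal Length Scales for One-Bubble Solutions to the Energy Critical Yang-Mills and Wave Maps Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

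\begin{abstract}
We consider the equivariant $SO(4)$ Yang-Mills equation on $\mathbb{R}^{1+4}$, and classify its smooth solutions which resolve into one soliton and radiation. If such a solution blows up at a finite time $T$, then its length scale is asymptotic to $\sqrt{2/3}\,(T-t)|\log(T-t)|^{-1/2}$. Thus the rate predicted by Bizo\'n, Ovchinnikov and Sigal, and obtained by Rapha\"el and Rodnianski for an open set of prepared data, is the only possible one. If the solution is global and its data are mildly localized, then the length scale either converges to a positive limit or is asymptotic to $\sqrt{2/3}\,t(\log t)^{-1/2}$. All three behaviors occur, and collapse and expansion are both stable. No smallness is assumed. The same results hold, with explicit constants, for $k$-equivariant wave maps into $\mathbb{S}^2$ for every $k\geq2$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
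The Yang-Mills equations $D^\mu F_{\mu\nu}=0$ on $\mathbb{R}^{1+4}$ have a conserved energy which is invariant under scaling. For the gauge group $SO(4)$ and potentials of the form $A_\mu^{ij}=(\delta^i_\mu x^j-\delta^j_\mu x^i)(u(t,|x|)-1)/|x|^2$, they become a scalar equation of the form
\begin{equation}\label{eq}
\partial_{tt}u-\partial_{rr}u-\frac1r\partial_ru+\frac{g(u)g'(u)}{r^2}=0,\qquad r>0.
\end{equation}
So does the equation for $k$-equivariant wave maps from $\mathbb{R}^{1+2}$ to $\mathbb{S}^2$. We treat the two problems together:
\begin{align*}
\text{(YM)}&\qquad g(u)=u^2-1,&Q(r)&=\frac{1-r^2}{1+r^2},&k&=2;\\
\text{(WM)}&\qquad g(u)=k\sin u,&Q(r)&=2\arctan r^k,&k&\geq2.
\end{align*}
The soliton $Q$ satisfies $rQ'=g(Q)$, with $g'(Q(0))=k$ and $g'(Q(\infty))=-k$. The conserved energy is
\[
\mathsf{E}(u,\partial_tu)=\frac12\int_0^\infty\Big((\partial_tu)^2+(\partial_ru)^2+\frac{g(u)^2}{r^2}\Big)r\,dr .
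\]
Radiation is described by the linear equation
\begin{equation}\label{lin}
\partial_{tt}v-\partial_{rr}v-\frac1r\partial_rv+\frac{k^2}{r^2}v=0,
\end{equation}
and we write $\|(v_0,v_1)\|_{\mathcal{H}(R)}^2=\int_0^R(v_1^2+(\partial_rv_0)^2+r^{-2}v_0^2)\,r\,dr$.

By the soliton resolution theorem \cite{JL}, every finite energy solution decomposes into rescaled solitons and radiation. That theorem does not determine the length scales. Our goal is to determine them when there is one soliton.

\begin{definition}\label{onebubble}
A finite energy solution $u$ of \eqref{eq}, with maximal forward interval of existence $[0,T)$, is a \emph{one-bubble solution} if there is a continuous function $\lambda_0(t)>0$ with the following property. If $T<\infty$, then
\[
\lim_{t\to T}\frac{\lambda_0(t)}{T-t}=0,\qquad \lim_{R\to0}\limsup_{t\to T}\big\|\big(u(t)-Q(\cdot/\lambda_0(t)),\partial_tu(t)\big)\big\|_{\mathcal{H}(R)}=0 .
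\]
If $T=\infty$, then, for some finite energy solution $v_L$ of \eqref{lin},
\[
\lim_{t\to\infty}\frac{\lambda_0(t)}{t}=0,\qquad \lim_{t\to\infty}\big\|\big(u(t)-Q(\cdot/\lambda_0(t))-v_L(t),\partial_t(u-v_L)(t)\big)\big\|_{\mathcal{H}(\infty)}=0 .
\]
\end{definition}

\begin{definition}
A solution is \emph{smooth} if $r^{-k}(u-Q(0))$ is a smooth function of $(t,r^2)$, and similarly for data. For $0<\gamma<\frac12$, let $\mathcal{D}_\gamma$ be the set of smooth data $(u_0,u_1)$ for which
\[
\sup_{r\geq1}\,r^\gamma\Big(\sum_{j\leq2}|(r\partial_r)^j(u_0-Q(\infty))|+\sum_{j\leq1}r|(r\partial_r)^ju_1|\Big)<\infty .
\]
We equip $\mathcal{D}_\gamma$ with the topology given by this seminorm, together with $C^\infty_{loc}$ convergence of $r^{-k}(u_0-Q(0),u_1)$.
\end{definition}

The value $\gamma=0$ would correspond to the scaling of the energy, so the decay assumption is weak. Put
\begin{equation}\label{cstar}
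c_*=\sqrt{\frac23}\quad\text{for (YM)},\qquad c_*=2\Big(\frac{\pi}{2k^2(k-1)\sin(\pi/k)}\Big)^{\frac1{2k-2}}\quad\text{for (WM)}.
\end{equation}
We prove the following classification.

\begin{theorem}\label{main}
Let $u$ be a smooth one-bubble solution of \textup{(YM)} or \textup{(WM)}. If $T<\infty$, then
\begin{equation}\label{collapse}
\lambda_0(t)=(c_*+o(1))\frac{T-t}{|\log(T-t)|^{\frac1{2k-2}}},\qquad t\to T .
\end{equation}
If $T=\infty$ and the data belong to $\mathcal{D}_\gamma$ for some $\gamma$, then, as $t\to\infty$, either
\begin{equation}\label{static}
\lambda_0(t)\to\lambda_\infty\in(0,\infty),
\end{equation}
or
\begin{equation}\label{expand}
\lambda_0(t)=(c_*+o(1))\frac{t}{(\log t)^{\frac1{2k-2}}}.
\end{equation}
\end{theorem}

Let $\mathcal{O}_-$, $\mathcal{M}$ and $\mathcal{O}_+$ be the sets of data in $\mathcal{D}_\gamma$ which generate one-bubble solutions satisfying \eqref{collapse}, \eqref{static} and \eqref{expand}, respectively.

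\begin{theorem}\label{portrait}
The sets $\mathcal{O}_-$ and $\mathcal{O}_+$ are open in $\mathcal{D}_\gamma$, and $(Q,0)\in\mathcal{M}$ lies in the closure of each of them. Every element of $\mathcal{D}_\gamma$ with energy less than $3\mathsf{E}(Q,0)$ belongs to exactly one of $\mathcal{O}_-$, $\mathcal{M}$, $\mathcal{O}_+$. In particular, every path of such data from $\mathcal{O}_-$ to $\mathcal{O}_+$ meets $\mathcal{M}$.
\end{theorem}

\begin{remark}
Some regularity is necessary for \eqref{collapse}. Krieger, Schlag and Tataru \cite{KST} constructed finite energy one-bubble solutions of (YM), of limited regularity, with length scale $(T-t)|\log(T-t)|^{-\nu}$ for any $\nu>\frac32$. The restriction $k\geq2$ is also necessary, since for $k=1$ smooth data give rise to infinitely many different rates \cite{Jeong}.
\end{remark}

\begin{remark}
We do not treat solutions with several bubbles, or perturbations which break the equivariance. We also do not prove that $\mathcal{M}$ is a manifold.
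\end{remark}

We now discuss earlier work. The starting point of this paper is the work of Pillai \cite{Pillai}. He constructed global one-bubble solutions of (YM) whose radiation can be only logarithmically better than energy class, and described the result as a step towards a stability theory for the soliton. The length scales of all of his solutions converge. Theorems \ref{main} and \ref{portrait} show that for smooth localized data there is exactly one other global behavior, and that it occurs on an open set. To our knowledge, solutions satisfying \eqref{expand} had not been constructed before.

Collapse of the Yang-Mills soliton was observed numerically by Bizo\'n and Tabor \cite{BT}, and the law \eqref{collapse} for (YM) was derived formally by Bizo\'n, Ovchinnikov and Sigal \cite{BOS}. Rodnianski and Sterbenz \cite{RS} proved stable blow-up for (WM) with $k\geq4$. The closest result to ours is that of Rapha\"el and Rodnianski \cite{RR}, who obtained the rate in \eqref{collapse} for an open set of data. Their data are chosen so that a bootstrap argument can be started. We show that every smooth one-bubble blow-up reaches this regime. Jendrej, Yin and Zhao \cite{JYZ} recently showed that the radiation left at a singularity of (WM) is never smooth. For $k=1$, Jendrej, Lawrie and Rodriguez \cite{JLR} determined the rate from a prescribed radiation. Solutions with several bubbles are constructed in \cite{JK,KP,HK}.

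Classifications of this kind are known for some other critical equations. We mention the work of Martel, Merle and Rapha\"el \cite{MMR} on gKdV, and of Kim \cite{Kim} on the self-dual Chern-Simons-Schr\"odinger equation. The ideas that we take from earlier papers are identified in Section \ref{summary}.

\section{Notation}
Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$ depend only on $g$. We write
\[
L=\partial_t+\partial_r,\quad \Lb=\partial_t-\partial_r,\quad \Lambda=r\partial_r,\quad \jy=1+y,\quad \omega(y)=\min(y,y^{-1})^k .
\]
Let $\phi=\Lambda Q=g(Q)$, so that $|\phi|\approx\omega$. Set
\[
c_0=\int_0^\infty\phi^2y\,dy,\qquad \kappa=\lim_{y\to\infty}y^k\phi(y).
\]
For (YM), $(c_0,\kappa)=(\frac83,-4)$, and for (WM), $(c_0,\kappa)=(\frac{2\pi}{\sin(\pi/k)},2k)$. In both cases,
\begin{equation}\label{cstar2}
c_*^{2-2k}=(k-1)4^{1-k}\kappa^2/c_0 .
\end{equation}
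We fix a smooth function $0\le\chi\le1$ which equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. We also fix $0\leq Z\in C_c^\infty((\frac12,2))$ with $\int Z\,\frac{dy}y=1$.

We work in the cone $r\leq|t|$, with $t<0$ for blow-up and $t>0$ for global solutions. There we write
\[
\iota=\operatorname{sign}t,\quad\tau=|t|,\quad s=\iota\log\tau,\quad\rho=\frac r\tau,\quad\zeta=1-\frac rt,\quad\xi=\frac{\rho}{1+\sqrt{1-\rho^2}} .
\]
Thus $s\to\infty$ in both cases, and $\zeta\in[1,2]$ if $\iota=-1$. A dot denotes $\frac d{ds}=\tau\frac d{dt}$. Integrals in $r$ without limits are over $(0,\tau)$. Given a length scale $\lambda(t)$, we put
\[
y=\frac r\lambda,\quad\beta=\lambda',\quad p=\frac{\lambda'}{\lambda},\quad\mu=\frac\lambda\tau,\quad [z]_i=\int z(r)\,(\Lambda^iZ)(y)\frac{dr}r,\quad[z]=[z]_0 .
\]
The functions $Q,\phi,\omega$ are then evaluated at $y$.

We use three known facts.
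\begin{enumerate}
\item[(F1)] Equation \eqref{eq} is locally well posed in the energy space, and the energy bounds $\|u-u|_{r=0}\|_{L^\infty}$. Smooth data give solutions which are smooth throughout their interval of existence. On compact subintervals, these depend continuously on the data in $C^\infty_{loc}$. See \cite{ST,CKM}.
\item[(F2)] If $v_L$ is a finite energy solution of \eqref{lin}, then $\|v_L(t)\|_{L^\infty}\to0$, and
\[
\lim_{A\to\infty}\limsup_{t\to\infty}\|(v_L,\partial_tv_L)(t)\|_{\mathcal{H}(t-A)}=0 .
\]
See \cite{CKS}, noting that $r^{-k}v_L$ is a free radial wave in dimension $2k+2$.
\item[(F3)] (\cite[Theorem 1 and Remark 1.3]{JL}.) Up to an error which tends to $0$ in $\mathcal{H}(\infty)$ as $t\to T$, every finite energy solution is the sum of a constant, of $N$ solitons $\pm Q(r/\lambda_j(t))$ with $\lambda_1\ll\dots\ll\lambda_N$, and of a radiation term. The energies of these pieces add up to that of $u$. If $T=\infty$, then $\lambda_N\ll t$ and the radiation solves \eqref{lin}. If $T<\infty$, then $N\geq1$, $\lambda_N\ll T-t$, and the radiation is a fixed finite energy pair.
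\end{enumerate}
Up to the discrete symmetries of \eqref{eq}, Definition \ref{onebubble} is the case $N=1$ of (F3). We use (F3) only for Theorem \ref{portrait}.

\section{Summary of the proof}\label{summary}
The hypotheses give smallness in the energy norm inside a cone. They give no smallness in a stronger norm, and no sign for $\lambda'$. Our estimates must therefore hold without a bootstrap assumption on these quantities.

\medskip\noindent\textbf{1. The ansatz.} We use the variables $E=\partial_tu$ and $B=\partial_ru-g(u)/r$. Then $B$ solves a wave equation with a repulsive potential and a null form nonlinearity. The repulsivity, and its use in Morawetz estimates, come from \cite{RS}. We subtract a truncation of the explicit self-similar solution used by C\^ote \cite{Cote}. As in \cite{RR}, its parameter is exactly $\lambda'$.

\medskip\noindent\textbf{2. The remainder.} Integration along characteristics, a classical device for \eqref{eq} (see \cite{ST92}), shows that the \emph{incoming} component $E+B$ of a smooth solution is pointwise $o(1/r)$. No such bound is available for the outgoing component. We therefore use only multiples of $L$ as multipliers for $B$, as in the method of Dafermos and Rodnianski \cite{DR}. Every nonlinear error then contains an incoming factor. This gives a monotonicity formula at the $H^2$ level, Proposition \ref{mono}, which holds however large the $H^2$ norm is.

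\medskip\noindent\textbf{3. The modulation equation.} A corrected version $X$ of $\tau\lambda'/\lambda$ solves a perturbed logistic equation. In the spirit of \cite{MMR}, we combine $X$ and the functional of step 2 into one Lyapunov function. This forces $X$ to converge to an equilibrium. One equilibrium gives \eqref{static}, and the other gives an almost self-similar regime.

\medskip\noindent\textbf{4. The constant.} In the almost self-similar regime, the kinetic energy of the soliton is about $\frac{c_0}2\mu^2$, and the field at $r\approx\tau$ has size $\mu^k$. We identify that field by compactness and a Liouville argument. Its energy flux is the same for collapse and for expansion, and determines $c_*$.

\section{Construction of the ansatz}
\subsection{The equations in null form}
With $E=\partial_tu$ and $B=\partial_ru-g(u)/r$, equation \eqref{eq} gives
\begin{equation}\label{EB}
\partial_tE=\Big(\partial_r+\frac{1+g'(u)}r\Big)B,\qquad\partial_tB=\Big(\partial_r-\frac{g'(u)}r\Big)E .
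\end{equation}
Define
\[
W=\frac{\frac12+g'(u)}r,\qquad V=\frac{P(u)-\frac14}{r^2},\qquad P=(1+g')^2-gg'' .
\]
For (YM), $P=1+2(1+u)^2$, and for (WM), $P=1+k^2+2k\cos u$. Hence
\begin{equation}\label{repulsive}
P\geq1,\qquad P'(Q)g(Q)\leq0 .
\end{equation}
Given a pair $(E_a,B_a)$, let $(\tE,\tB)=(E-E_a,B-B_a)$, and define $R_1,R_2$ by
\begin{equation}\label{EBtilde}
\partial_t\tE=\Big(\partial_r+\frac{1+g'(u)}r\Big)\tB+R_1,\qquad\partial_t\tB=\Big(\partial_r-\frac{g'(u)}r\Big)\tE+R_2 .
\end{equation}
The \emph{components} of $(\tE,\tB)$ are
\[
f=\sqrt r(\tE+\tB),\qquad h=\sqrt r(\tE-\tB),\qquad b=\sqrt r\tB,\qquad F=\partial_rf-W\sqrt r\tE .
\]

\begin{lemma}
Let $S_i=\sqrt rR_i$ and $S_\pm=S_1\pm S_2$. Then
\begin{equation}\label{null}
\begin{gathered}
\Lb f=-Wh+S_+,\qquad Lh=Wf+S_-,\qquad Lb=F+S_2,\qquad Lf=2F+Wf+S_+,\\
\Lb F=-Vb-g''(u)fh\,r^{-3/2}+S_F,
\end{gathered}
\end{equation}
where $\sqrt rS_F=g''(u)(B_a\tB-E_a\tE)+(\Lambda-g'(u))R_1+(\Lambda+\frac12)R_2$.
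\end{lemma}
\begin{proof}
With $e=\sqrt r\tE$, the system \eqref{EBtilde} reads $e_t=b_r+Wb+S_1$, $b_t=e_r-We+S_2$. This gives the first line of \eqref{null}, and also
\[
\Lb F=(W_r-W^2)b-W_te+(\partial_r-W)S_1+\partial_rS_2 .
\]
Now use $W_r-W^2=-V+g''(u)B/r$, $W_t=g''(u)E/r$ and $e^2-b^2=fh$.
\end{proof}

We write $\ff,\hh,\FF$ for the components of $(E,B)$ itself. They solve \eqref{null} without sources. In particular,
\begin{equation}\label{flux}
\Lb(\ff^2)+L(\hh^2)=0 .
\end{equation}
So, on an incoming null segment from $(t_a,r_a)$ to $(t,r)$, we have $2\int\hh^2dt\leq\int_0^{r_a}(\ff^2+\hh^2)(t_a)\,dr$. Suppose that this is at most $\delta^2\le1$, and that $|u|\lesssim1$. Then \eqref{null} and the Cauchy-Schwarz inequality give
\begin{equation}\label{transport}
|\ff(t,r)|\leq|\ff(t_a,r_a)|+C\delta r^{-1/2},\qquad|\FF(t,r)|\leq|\FF(t_a,r_a)|+C\delta r^{-3/2},
\end{equation}
where the second estimate requires $r^{1/2}|\ff|\lesssim\delta$ along the segment.

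\begin{lemma}\label{exterior}
Let $0<\gamma<\frac12$. Suppose that, at time $t_a$, we have $\int_0^\infty(\ff^2+\hh^2)dr\leq A^2$, and $r^{1/2}(|\ff|+|\hh|)+r^{3/2}|\FF|\leq Ar^{-\gamma}$ for $r\geq1$. Then, for $r\geq t\geq\max(t_a,1)$, and as long as $u$ exists,
\[
r^{1/2}|\ff(t,r)|+r^{3/2}|\FF(t,r)|+r^{-1/2}\int_t^r|\hh(t,r')|\,dr'\leq CA(1+A)r^{-\gamma}.
\]
Here $C$ also depends on $\gamma$, $t_a$ and $\|u\|_{L^\infty}$.
\end{lemma}
\begin{proof}
Consider the incoming segment from time $t_a$ to $(t,r)$. At its points $(t',r')$ we have $r'\approx r$, and $r'-(t'-t_a)$ ranges in $[t_a,Cr]$. By \eqref{flux}, the integral of $\hh^2$ over the segment is at most $A^2$. Over the part where $r'-(t'-t_a)\geq R\geq1$, it is $O(A^2R^{-2\gamma})$. Summing over dyadic $R$ gives $\int|\hh|\,dt'\lesssim Ar^{1/2-\gamma}$. The same argument applies on a time slice. The bounds on $\ff$, and then on $\FF$, follow by integrating \eqref{null} along the segment.
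\end{proof}

\subsection{Reduction to a light cone}
\begin{definition}\label{adm}
A smooth solution is \emph{$\delta$-admissible} on an interval $I\not\ni0$ if there is a smooth $\lambda(t)>0$ such that, for $t\in I$ and $r\leq\tau$,
\[
[u-Q]=0,\quad\mu\leq\delta,\quad|u-Q|\leq\delta,\quad\int(\ff^2+\hh^2)dr\leq\delta^2,\quad r^{1/2}|\ff|+r^{3/2}|\FF|\leq\delta .
\]
We put $\varpi=(\tau\ff^2+\tau^3\FF^2)|_{r=\tau}$ if $\iota=1$, and $\varpi=0$ if $\iota=-1$.
\end{definition}

\begin{lemma}\label{reduction}
Let $u$ be as in Theorem \ref{main}, and let $\delta>0$. After a time translation, $u$ is $\delta$-admissible on an interval $[t_0,0)$ if $T<\infty$, and on an interval $[t_0,\infty)$ if $T=\infty$. Moreover $\lambda/\lambda_0\to1$, $\mu\to0$, and $\varpi=O(e^{-2\gamma s})$ if $T=\infty$. If $T<\infty$, then the blow-up time is $0$, and for any fixed $K$ the bounds of Definition \ref{adm} hold on $r\leq K\tau$ for $t$ near $0$.
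\end{lemma}
\begin{proof}
Let $\delta'\ll\delta$. By Definition \ref{onebubble} and (F2), we can translate time so that $(u-Q(\cdot/\lambda_0),\partial_tu)$ eventually has norm at most $\delta'$ in $\mathcal{H}(R)$. Here $R$ is a small constant if $T<\infty$, and $R=t$ if $T=\infty$. This norm controls $u-Q(\cdot/\lambda_0)$ in $L^\infty$ and $(\ff,\hh)$ in $L^2$. For $\lambda\approx\lambda_0$, the derivative of $[u]$ with respect to $\log\lambda$ is bounded away from zero, because $\phi$ has a fixed sign. Since $u(t,\lambda_0\,\cdot)\to Q$ locally uniformly, the implicit function theorem gives a smooth $\lambda$ with $[u-Q]=0$ and $\lambda/\lambda_0\to1$.

It remains to prove the pointwise bounds. If $T<\infty$, apply the first part of \eqref{transport} from a fixed time $t_a$ near $0$. Since $\ff(t_a)$ is locally bounded, $r^{1/2}|\ff|\lesssim\delta'$ for all $t\geq t_a$ and all sufficiently small $r$. Then apply the second part from a later fixed time, at which $\FF$ is locally bounded. If $T=\infty$, the incoming ray through $(t,r)$ enters the cone at $t_a=r_a=\frac{t+r}2\geq r$. We apply \eqref{transport} from that point, and use Lemma \ref{exterior}, which also bounds $\varpi$.
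\end{proof}

From here to the end of Section \ref{modsec}, $u$ is $\delta$-admissible and $\delta$ is sufficiently small. We have $\frac d{dt}[z]_i=[\partial_tz]_i-p[z]_{i+1}$. Therefore
\begin{equation}\label{beta}
[E]=p[u]_1=-p([\phi]+O(\delta)),\qquad\text{so}\qquad|\beta|\lesssim\|(\ff,\hh)\|_{L^2(0,\tau)}\leq\delta .
\end{equation}

\subsection{The profile}
A function of $\rho\in(0,1)$ alone solves \eqref{eq} if and only if $(\xi\partial_\xi)^2u=g(u)g'(u)$, where $\xi\partial_\xi=\sqrt{1-\rho^2}\,\rho\partial_\rho$. So $Q(c\xi)$ is a solution for every $c>0$.

Fix a smooth, even, positive function $\theta$ with $\theta(x)=2/(1+\sqrt{1-x^2})$ for $|x|\leq\frac12$, and $\theta(x)=1$ for $|x|\geq1$. Define
\[
U(y,\beta)=Q\big(a(\beta)\,y\,\theta(\beta y)\big),\qquad E_a=-p\Lambda U,\qquad B_a=\partial_rU-\frac{g(U)}r .
\]
Here $a(\beta)=1+O(\beta^2)$ is the smooth even function for which $[U-Q]=0$. We regard $E_a$ and $B_a$ as functions of $(r,\lambda,\beta)$, and put
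\[
\ve=u-U,\qquad\Psi=\Big(\partial_r+\frac{1+g'(U)}r\Big)B_a-\beta\partial_\lambda E_a .
\]
From now on, $\tE,\tB,f,h,b,F$ refer to this choice of $(E_a,B_a)$. Since $\beta\partial_\lambda B_a=(\partial_r-g'(U)/r)E_a$,
\begin{equation}\label{R}
R_1=\frac{g'(u)-g'(U)}rB_a-\beta'\partial_\beta E_a+\Psi,\qquad R_2=-\frac{g'(u)-g'(U)}rE_a-\beta'\partial_\beta B_a .
\end{equation}

\begin{lemma}\label{profile}
For $i=0,1,2$,
\begin{gather*}
|\Lambda^iE_a|+|\Lambda^iB_a|\lesssim|p|\omega,\qquad|\Lambda^i\Psi|\lesssim p^2\omega\one_{r|p|\geq1/2},\\
|\Lambda^i(U-Q)|+|\Lambda^i(\lambda\partial_\beta E_a+\phi)|+|\Lambda^i(\lambda\partial_\beta B_a)|\lesssim\min(1,|\beta|\jy)\,\omega .
\end{gather*}
\end{lemma}
\begin{proof}
Let $\Gamma(x)=x\theta'(x)/\theta(x)$, which is $O(x^2)$ and is supported in $|x|\leq1$. Then
\[
E_a=-p(1+\Gamma(\beta y))g(U),\qquad B_a=\frac{\Gamma(\beta y)}rg(U),\qquad\beta\partial_\beta U=\Big(\frac{\beta a'}a+\Gamma(\beta y)\Big)g(U),
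\]
and $|\Lambda^ig(U)|\lesssim\omega$. These formulae give all of the stated sizes. Finally, $\Psi$ is the error made by $U(r/\lambda,\beta)$ in \eqref{eq} when $\beta$ is constant and $\lambda=\beta t$. For $|\beta|y\leq\frac12$ that function has the form $Q(c\xi)$, so $\Psi=0$ there.
\end{proof}

Since $r|p|\omega\lesssim|\beta|$, the remainder inherits the bounds
\begin{equation}\label{small}
|\ve|+r^{1/2}|f|+r^{3/2}|F|\lesssim\delta,\qquad\int(f^2+h^2)dr\lesssim\delta^2 .
\end{equation}
We also note that
\begin{equation}\label{Lu}
rLu=g(u)+\sqrt r\,\ff=g(Q)+O(\delta).
\end{equation}

\subsection{Hardy inequalities and an estimate on $\lambda''$}
\begin{lemma}\label{hardy}
Suppose that $\Lambda z-\alpha z=Y$ on $(0,\tau]$, where $|\alpha(r)-g'(Q)|\leq\frac1{10}$. Then, for $0\leq i,j\leq3$, and for any interval $J$ with $[\frac\lambda2,2\lambda]\subset J\subset(0,\tau]$,
\[
\int\zeta^jy^{-i}z^2\frac{dr}r\lesssim[z]^2+\int\zeta^jy^{-i}Y^2\frac{dr}r,\qquad\sup_Jz^2\lesssim[z]^2+\int_JY^2\frac{dr}r .
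\]
\end{lemma}
\begin{proof}
Let $z_0=\exp\int_\lambda^r\alpha\frac{dr'}{r'}$, so that $z=z_0\big(z(\lambda)+\int_\lambda^r\frac Y{z_0}\frac{dr'}{r'}\big)$. Averaging against $Z$ gives $|z(\lambda)|\lesssim|[z]|+\int_{\lambda/2}^{2\lambda}|Y|\frac{dr}r$. If $r'$ lies between $\lambda$ and $r$, then $\zeta(r)\lesssim\zeta(r')$ and
\[
\frac{z_0(r)}{z_0(r')}\lesssim\min\Big(\frac r{r'},\frac{r'}r\Big)^{k-\frac1{10}} .
\]
Since $k-\frac1{10}>\frac32$, both estimates follow from Young's convolution inequality in $\log r$.
\end{proof}

We have $[\ve]=0$ and $\Lambda\ve-(g(u)-g(U))=r\tB$. Lemma \ref{hardy} gives
\begin{equation}\label{hardyeps}
\int\zeta^{1/2}\frac{\ve^2}{r^4}dr\lesssim\int\zeta^{1/2}\frac{b^2}{r^3}dr,\qquad\sup_{[\lambda/2,2\lambda]}\ve^2\lesssim\int_{\lambda/2}^{2\lambda}b^2dr .
\end{equation}
Next, $\partial_t\ve=\tE-\beta'\partial_\beta U$ and $[\partial_\beta U]=0$. Differentiating $[\ve]=0$, we get
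\begin{equation}\label{orthE}
[\tE]=p[\ve]_1 .
\end{equation}
Hence $z=\tE+\tB$ satisfies $[z]^2\lesssim\int_{\lambda/2}^{2\lambda}r^{-2}b^2dr$. It also satisfies $\Lambda z-g'(u)z=\sqrt r(F-Wb)$. Since $h=f-2b$, Lemma \ref{hardy} gives, for $0\leq j\leq3$ and $J=[\lambda/K,K\lambda]\subset(0,\tau]$ with $K\geq2$,
\begin{equation}\label{hardyf}
\int\zeta^j\frac{f^2+h^2}{r^2}dr\lesssim\int\zeta^j\Big(F^2+\frac{b^2}{r^2}\Big)dr,\qquad\int_J\frac{f^2+h^2}{r^3}dr\lesssim_K\int_J\Big(\frac{F^2}\lambda+\frac{b^2}{r^3}\Big)dr .
\end{equation}

\begin{lemma}\label{betaprime}
Let $q_0^2=\int_{\lambda/2}^{2\lambda}(\tE^2+\tB^2)\frac{dr}r$. Then $|\beta'|\lesssim q_0$.
\end{lemma}
\begin{proof}
Differentiating \eqref{orthE} gives
\[
[\partial_t\tE]=2p[\tE]_1+\Big(\frac{\beta'}\lambda-p^2\Big)[\ve]_1-p\beta'[\partial_\beta U]_1-p^2[\ve]_2 .
\]
On $[\frac\lambda2,2\lambda]$ we have $|\ve|\lesssim\min(\delta,\lambda q_0)$. So the right side is $O(\lambda^{-1}(q_0+\delta|\beta'|))$. By \eqref{EBtilde}, \eqref{R} and an integration by parts, the left side is $\lambda^{-1}\beta'([\phi]+O(\delta))+O(\lambda^{-1}q_0)$.
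\end{proof}

\section{Estimates on the remainder}
Define
\[
w=\frac1{\lambda\jy^{3/2}}+\frac1{\tau\zeta^{1/2}},\qquad G=\frac{\zeta^{-1/2}f^2+\zeta^{1/2}h^2}{r^3},\qquad D=\int(wF^2+G)\,dr,\qquad\dd=\tau^3D .
\]
This section is devoted to the following proposition.

\begin{proposition}\label{mono}
There are a constant $\sigma>0$ and a functional $n(t)$ such that
\begin{equation}\label{coercive}
\tau^2\int\zeta^3\Big(F^2+\frac{f^2+h^2}{r^2}\Big)dr\lesssim n\lesssim\tau^2\int\Big(F^2+\frac{f^2+h^2}{r^2}\Big)dr
\end{equation}
and
\begin{equation}\label{lyap}
\dot n+\sigma n+c\,\dd\leq C\big(\delta|\tau p|^3\one_{\tau|p|>2}+\mu^{2k}+\varpi\big).
\end{equation}
\end{proposition}

We write $\Theta=\delta|p|^3\one_{\tau|p|>2}+\mu^{2k}\tau^{-3}$.

\subsection{Estimates on the source terms}
\begin{lemma}\label{sources}
Let $\Sigma=|R_1-\beta'\phi/\lambda|+|R_2|+\sqrt r|S_F|$ and $m_0=|\beta|^{1/2}|p|\one_{r|p|\geq1/2}$. Then
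\begin{gather}
\int\Big(\zeta^{1/2}\Sigma^2+\frac{S_F^2}w\Big)dr\lesssim\delta D+\Theta,\label{source1}\\
\int m_0\Big(F^2+\zeta^{1/2}\frac{f^2+h^2}{r^2}\Big)dr\lesssim\delta^{1/2}D+\Theta .\label{source2}
\end{gather}
\end{lemma}
\begin{proof}
We have $r\zeta^{1/2}\lesssim w^{-1}\lesssim\zeta^{1/2}\min(\tau,\lambda\jy^{3/2})$. So, for \eqref{source1}, it suffices to estimate $\int\frac{\Sigma^2}{rw}dr$. We use \eqref{R} and Lemma \ref{profile}, together with
\[
\partial_r\ve=\tB+O(|\ve|/r),\qquad(\Lambda-g'(u))\phi=(g'(Q)-g'(u))\phi=O(\delta\omega).
\]
The result is
\[
\Sigma\lesssim\delta^{1/2}\frac{|\beta'|}\lambda\jy^{1/2}\omega+|p|\omega\Big(|\tE|+|\tB|+\frac{|\ve|}r\Big)+p^2\omega\one_{r|p|\geq1/2}.
\]
The first term contributes $O\big(\delta\lambda^{-1}\beta'^2\int_0^\infty\jy^{5/2}\omega^2\frac{dy}y\big)$. This is $O(\delta D)$, by Lemma \ref{betaprime} and $k\geq2$. By \eqref{hardyeps}, the second term contributes at most a constant times
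\[
\beta^2\int y\jy^{3/2}\omega^2\,\zeta^{1/2}\Big(\tE^2+\tB^2+\frac{\ve^2}{r^2}\Big)\frac{dr}{r^2}\lesssim\delta^2D .
\]
If $\tau|p|\leq2$, the third term is supported in $r\geq\tau/4$, and contributes $O(\mu^{2k}\tau^{-3})$. Otherwise, it contributes $O(p^4\lambda|\beta|^{2k-3/2})=O(\delta|p|^3)$.

If $\tau|p|\leq2$, then $m_0\lesssim\delta^{1/2}/\tau$, which gives \eqref{source2}. Otherwise, \eqref{small} bounds the left side of \eqref{source2} by $C\delta^2|p|^3$.
\end{proof}

\subsection{Proof of Proposition \ref{mono}}
Let $\nu=2+\iota\sigma$, with $\sigma\in(0,1]$ to be chosen. Until then, the constants are independent of $\sigma$. Set
\[
m=2-\jy^{-1/2},\qquad H=|t-r|^\nu=\tau^\nu\zeta^\nu,\qquad\widehat H=\begin{cases}H,&\iota=-1,\\ t^\nu\exp(8-8\sqrt\zeta),&\iota=1.\end{cases}
\]
Direct computation shows that
\begin{equation}\label{weights}
\begin{gathered}
LH=0,\qquad\widehat H\approx\tau^\nu,\qquad\Lb\widehat H\leq-c\tau^{\nu-1}\zeta^{-1/2},\qquad|\widehat H-H|\lesssim\tau^\nu\rho,\\
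1\leq m\leq2,\qquad0\leq r\partial_rm\leq\tfrac15,\qquad|\partial_tm|\leq\tfrac12\partial_rm+m_0 .
\end{gathered}
\end{equation}
For a small constant $c_1>0$, define
\[
\mathcal{X}=m\widehat HF^2,\qquad\mathcal{Y}_0=mH\Big(Vb^2+\frac{g''(u)f^2h}{2r^{3/2}}\Big),\qquad\mathcal{Y}=\mathcal{Y}_0-c_1Hg'(u)\frac{h^2}{r^2}.
\]
These densities vanish at $r=0$, because $u$ is smooth. Hence
\begin{equation}\label{ddt}
\frac d{dt}\int(\mathcal{X}+\mathcal{Y})dr=\int(\Lb\mathcal{X}+L\mathcal{Y})dr+\big((1+\iota)\mathcal{X}-(1-\iota)\mathcal{Y}\big)\big|_{r=\tau}.
\end{equation}
By \eqref{small}, the cubic term in $\mathcal{Y}_0$ is $O(\delta Hr^{-2}(b^2+h^2))$. At $r=\tau$ we have $g'(u)=-k+O(\delta)$, so $\mathcal{Y}\geq0$ there if $\delta\ll c_1$. Also, by \eqref{hardyf}, if $\delta\ll c_1\ll1$, then
\begin{equation}\label{coercive2}
\int(\mathcal{X}+\mathcal{Y})dr\gtrsim\tau^\nu\int\zeta^\nu\Big(F^2+\frac{f^2+h^2}{r^2}\Big)dr .
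\end{equation}

\medskip\noindent\textbf{Step 1}: \emph{The terms $F$ and $b$.} By \eqref{null},
\begin{equation}\label{identity}
\begin{split}
\Lb\mathcal{X}+L\mathcal{Y}_0={}&\Lb(m\widehat H)F^2+HL(mV)b^2+2m\widehat HFS_F+2mHVbS_2\\
&-2m(\widehat H-H)F\big(Vb+g''(u)fh\,r^{-3/2}\big)+H\mathcal{C},
\end{split}
\end{equation}
where
\[
\mathcal{C}=mg''(u)fh\,r^{-3/2}(Wf+S_+)+\tfrac12f^2L\big(mg''(u)h\,r^{-3/2}\big).
\]
By \eqref{repulsive} and \eqref{Lu}, $LV=-2V/r+P'(u)Lu/r^2\leq-(2-C\delta)V/r$. Together with \eqref{weights}, this gives
\[
\Lb(m\widehat H)\leq\tau^\nu(-cw+Cm_0),\qquad L(mV)\leq-\frac Vr+m_0V .
\]
Using $Lh=Wf+S_-$, \eqref{Lu} and $|f|\lesssim\delta r^{-1/2}$, we get
\[
|\mathcal{C}|\lesssim\delta\Big((f^2+h^2)\Big(\frac1{r^3}+\frac{m_0}{r^2}\Big)+R_1^2+R_2^2\Big).
\]
The term containing $\widehat H-H$ is present only if $\iota=1$. For any $\eta>0$, it is bounded by
\[
C\tau^{\nu-1}|F|\frac{|f|+|h|}r\leq\tau^\nu(\eta wF^2+C_\eta\rho G).
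\]
The two source terms in \eqref{identity} are bounded by
\[
\eta\Big(\tau^\nu wF^2+H\frac{b^2}{r^3}\Big)+C_\eta\Big(\tau^\nu\frac{S_F^2}w+HR_2^2\Big).
\]

\medskip\noindent\textbf{Step 2}: \emph{The term $h$.} We write $Lh=Wh+2Wb+S_-$, and use \eqref{Lu}. This gives
\[
L\Big(-g'(u)\frac{h^2}{r^2}\Big)=\big((g'-2g'^2-gg'')(Q)+O(\delta)\big)\frac{h^2}{r^3}+O\Big(\frac{|hb|}{r^3}+\frac{|hS_-|}{r^2}\Big).
\]
As $y\to0$ and $y\to\infty$, the function $(g'-2g'^2-gg'')(Q)$ tends to $\pm k-2k^2\leq-6$. So there is a constant $K$ such that, with $J=[\lambda/K,K\lambda]$,
\[
L\Big(-g'(u)\frac{h^2}{r^2}\Big)\leq-\frac{h^2}{r^3}+C\Big(\frac{b^2}{r^3}+\one_J\frac{h^2}{r^3}+R_1^2+R_2^2\Big).
\]
By \eqref{source1}, Lemma \ref{betaprime} and \eqref{hardyf},
\[
\int_J\frac{h^2}{r^3}dr+\int\zeta^{1/2}(R_1^2+R_2^2)dr\lesssim\int_J\Big(wF^2+\frac{b^2}{r^3}\Big)dr+\delta D+\Theta .
\]
We fix $\eta$ and $c_1$ so small that the negative terms of Step 1 absorb the positive multiples of $wF^2$ and $b^2/r^3$. Since $\zeta^\nu r^{-3}(b^2+h^2)\gtrsim\zeta^4G$, Lemma \ref{sources} now yields
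\begin{equation}\label{almost}
\tau^{-\nu}\int(\Lb\mathcal{X}+L\mathcal{Y})dr\leq\int\big(-cwF^2+(-c\zeta^4+C\rho\one_{\iota=1})G\big)dr+C(\delta^{1/2}D+\Theta).
\end{equation}
If $\iota=-1$, then $\zeta\geq1$, and the boundary term in \eqref{ddt} is nonpositive. In that case the proposition follows, with $n=e^{-\sigma s}\int(\mathcal{X}+\mathcal{Y})dr$.

\medskip\noindent\textbf{Step 3}: \emph{The region $r\approx t$ when $\iota=1$.} Let $l=4(k+1)$ and $\psi(\rho)=\xi^l$. Then
\[
\psi'=\frac{l\psi}{\rho\sqrt{1-\rho^2}}\gtrsim\rho^{l-1}\zeta^{-1/2},\qquad0\leq1-\psi\lesssim\zeta^{1/2}.
\]
Define $\mathcal{I}=t^\sigma\int\big((1+\psi)f^2+(1-\psi)h^2\big)dr$. Apart from the terms containing $S_\pm$, the expression $\Lb(t^\sigma(1+\psi)f^2)+L(t^\sigma(1-\psi)h^2)$ equals
\[
t^{\sigma-1}\Big(\sigma(1+\psi)f^2+\sigma(1-\psi)h^2-\psi'\big((1+\rho)f^2+(1-\rho)h^2\big)-4t\psi Wfh\Big).
\]
Since $|W|\leq(k+1)/r$, our choice of $l$ gives
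\[
4t\psi|Wfh|\leq\psi'\sqrt{1-\rho^2}\,|fh|\leq\tfrac12\psi'\big((1+\rho)f^2+(1-\rho)h^2\big).
\]
The terms containing $S_\pm$ are at most $t^\nu\big(\sigma G+C\sigma^{-1}\rho^4\zeta^{1/2}(R_1^2+R_2^2)\big)$. Moreover, $\int\rho^4(\beta'\phi/\lambda)^2dr\lesssim\mu^3\beta'^2/\lambda\lesssim\delta D$. So, by \eqref{source1},
\begin{equation}\label{Iest}
t^{-\nu}\mathcal{I}'\leq\int(-c\rho^{l+2}+C\sigma)G\,dr+C\sigma^{-1}(\delta D+\Theta)+4t^{-2}f(t,t)^2 .
\end{equation}
Choose $M$ large, and then $\sigma$ small, so that
\[
-c(1-\rho)^4+C\rho-cM\rho^{l+2}+CM\sigma<0\qquad\text{on }[0,1].
\]
By Lemma \ref{profile}, the boundary terms satisfy
\[
(F^2+t^{-2}f^2)|_{r=t}\lesssim t^{-3}\big(\varpi+(tp)^2\mu^{2k}\big)\lesssim t^{-3}\varpi+\Theta .
\]
We add $M$ times \eqref{Iest} to \eqref{almost}, and take $\delta$ small. This proves \eqref{lyap} with
\[
n=e^{-\sigma s}\Big(\int(\mathcal{X}+\mathcal{Y})dr+M\mathcal{I}\Big).
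\]
In both cases, \eqref{coercive} follows from \eqref{coercive2} and the definition of $n$.\qed

\section{Solving the modulation equation}\label{modsec}
\subsection{The equation for $X$}
Define
\[
\ell=-\frac1{c_0\lambda^2}\int\tE\,\phi\,\chi(\rho)\,r\,dr,\qquad X=\tau(p+\ell).
\]

\begin{lemma}\label{riccati}
There is a function $\vartheta\geq0$, with $\vartheta^2\lesssim\dd$ and $\vartheta^3\lesssim\delta\dd$, such that
\begin{gather}
\frac d{ds}\log\lambda=\tau p=X+O(\vartheta),\label{loglambda}\\
\dot X=\iota X-X^2+O\big(\beta^2X^2+(1+|X|)\vartheta+\vartheta^2\big).\label{Xeq}
\end{gather}
\end{lemma}
\begin{proof}
Let $\vartheta=\tau q$, where
\[
q=\sum_{R=2^{-j}\tau,\ j\geq2}\Big(\int_R^{2R}\Big(\tE^2+\tB^2+\frac{\ve^2}{r^2}\Big)\frac{dr}r\Big)^{1/2}.
\]
By \eqref{small} and \eqref{hardyeps}, each summand is $O(\min(\delta/R,\sqrt{RD}))$. Hence $q^2\lesssim\tau D$ and $q^3\lesssim\delta D$. Also $|\beta'|\lesssim q_0\lesssim q$.

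We repeatedly use $\lambda^{-2}\omega\leq r^{-2}$. It gives $|\ell|\lesssim q$, which is \eqref{loglambda}, and
\[
-c_0\ell'=\lambda^{-2}\int\partial_t\tE\,\phi\chi\,r\,dr+O\big((|p|+\tau^{-1})q\big).
\]
We insert \eqref{EBtilde}. Since $\Lambda\phi=g'(Q)\phi$, an integration by parts turns the contribution of $\tB$ into
\[
\lambda^{-2}\int\tB\phi\,\big((g'(u)-g'(Q))\chi-\rho\chi'\big)dr=O\big(q^2+(|p|+\tau^{-1})q\big).
\]
Here we used $|u-Q|\lesssim|\ve|+|\beta|\jy\omega$. By Lemma \ref{profile}, the three terms of $R_1$ in \eqref{R} contribute, respectively,
\[
O(|p|q),\qquad\frac{\beta'}\lambda\big(c_0+O(|\beta|+\mu)\big),\qquad O(\beta^2p^2).
\]
As $\beta'/\lambda=p'+p^2$, we obtain
\[
(p+\ell)'+p^2=O\big(\beta^2p^2+(|p|+\tau^{-1})q+q^2\big).
\]
Multiplying by $\tau^2$ and using \eqref{loglambda} gives \eqref{Xeq}.
\end{proof}

By \eqref{Xeq} and Young's inequality, $\frac d{ds}(X|X|)\leq-|X|^3+C+C\delta\dd$. Also, $|\tau p|^3\lesssim|X|^3+\delta\dd$. So \eqref{lyap} shows that $\Phi=\delta^{-1/2}n+X|X|$ satisfies
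\begin{equation}\label{Phi}
\dot\Phi\leq C-\delta^{-1/2}(\sigma n+c\,\dd)-\tfrac12|X|^3 .
\end{equation}
When $\Phi<0$ we have $X^2\geq|\Phi|$, and hence $\dot\Phi\leq C-\frac12|\Phi|^{3/2}$. A sufficiently negative solution of this inequality reaches $-\infty$ in less than unit time. Thus there is a constant $K_1$, independent of $\delta$, such that
\begin{equation}\label{trap}
u\text{ is $\delta$-admissible for }s\in[s_1,s_1+1]\quad\Longrightarrow\quad\Phi(s_1)>-K_1 .
\end{equation}
If $|X|\leq\frac32$ and $\tau|p|>2$, then $\tau|p|\lesssim\vartheta$. So \eqref{lyap} also gives
\begin{equation}\label{lyap2}
\dot n+\sigma n+c\,\dd\leq C(\mu^{2k}+\varpi)\qquad\text{whenever }|X|\leq\tfrac32 .
\end{equation}

\subsection{The two regimes}
\begin{proposition}\label{regimes}
Let $u$ be as in Lemma \ref{reduction}, with $\delta$ sufficiently small. Then one of the following holds.
\begin{enumerate}
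\item[(a)] $\iota=1$, and $\lambda$ converges to a limit in $(0,\infty)$.
\item[(b)] $X\to\iota$, $\tau p\to\iota$, $\frac d{ds}\log\mu\to0$, and $n(s)+\int_s^{s+1}\dd\lesssim\mu(s)^{2k}$ for large $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{Phi}, $\dot\Phi\leq C-\sigma\Phi$. With \eqref{trap}, this gives $|\Phi|\lesssim1$ for large $s$. Integrating \eqref{Phi}, we get, for large $s$,
\[
\int_s^{s+1}|X|^3\lesssim1,\qquad\int_s^{s+1}\dd\lesssim\delta^{1/2}.
\]
Then \eqref{Xeq} gives $\int_s^{s+1}|\dot X|\lesssim1$, and so $|X|\lesssim1$. Therefore $x=X+\frac{1-\iota}2$ satisfies
\[
\dot x=x-x^2+\mathrm{err},\qquad|x|\leq C,\qquad\int_s^{s+1}|\mathrm{err}|\lesssim\delta^{1/4}.
\]

Let $\eta>0$. We claim that, if the integrals of $|\mathrm{err}|$ over unit intervals are eventually small enough in terms of $\eta$ and $C$, then $x$ eventually stays within $\eta$ of one of the points $0,1$. Indeed, by Gronwall's inequality, $x$ is close to an exact solution of the logistic equation on any interval of a fixed length. Exact solutions starting in $[-C,-\eta]$ leave $[-2C,2C]$ within a bounded time. So $x>-\eta$ eventually. Exact solutions starting in $[\eta,C]$ approach $1$ monotonically and uniformly. So, if $x\geq\eta$ at some late time, then eventually $|x-1|\leq\eta$. This proves the claim.

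Taking $\eta=\frac14$, we see that \eqref{lyap2} holds for large $s$. Since $\mu,\varpi\to0$, it follows that $n(s)+\int_s^{s+1}\dd\to0$. As $|\beta|=\mu\tau|p|\lesssim\mu(1+\vartheta)$, we have
\begin{equation}\label{err}
|\mathrm{err}|\lesssim\mu^2+\vartheta+\vartheta^2 .
\end{equation}
So the claim applies for every $\eta$, and $X\to0$ or $X\to\iota$. Note that
\begin{equation}\label{logmu}
\frac d{ds}\log\mu=\tau p-\iota=X-\iota+O(\vartheta).
\end{equation}

Suppose that $X\to0$. Since $\mu$ is bounded, \eqref{logmu} forces $\iota=1$ and $\mu=O(e^{-s/2})$. By \eqref{lyap2} and \eqref{err}, $\int_s^{s+1}(\vartheta+|\mathrm{err}|)$ decays exponentially. Integrating $\dot X=(1-X)X+\mathrm{err}$ from infinity gives
\[
|X(s)|\leq\int_s^\infty e^{-(s'-s)/2}|\mathrm{err}(s')|\,ds'
\]
for large $s$. So $X$ also decays exponentially, and (a) follows from \eqref{loglambda}.

Suppose that $X\to\iota$. By \eqref{logmu}, the oscillation of $\log\mu$ on $[s,s+1]$ tends to $0$. So $\mu$ decays more slowly than any exponential, and integration of \eqref{lyap2} gives $n+\int_s^{s+1}\dd\lesssim\mu^{2k}$. By \eqref{coercive} and the Cauchy-Schwarz inequality, $\lambda|\ell|\lesssim n^{1/2}$. Hence $\tau|\ell|\lesssim\mu^{k-1}\to0$, and (b) follows.
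\end{proof}

\section{The energy flux, and the proof of Theorem \ref{main}}
Case (a) of Proposition \ref{regimes} is \eqref{static}. We now assume case (b), and show that $\mu\sim c_*s^{-1/(2k-2)}$. This is \eqref{collapse} if $\iota=-1$, and \eqref{expand} if $\iota=1$.

\subsection{The field at the self-similar scale}
Let $\Omega=\{0<r<\iota t\}$. If $v$ solves \eqref{lin}, then the pair $(\partial_tv,\partial_rv+kv/r)$ solves \eqref{EB} with $g'(u)$ replaced by $-k$. We call this the \emph{free system}. Its null form is \eqref{null}, without sources or quadratic term, and with coefficients
\[
W_\infty=\frac{\frac12-k}r,\qquad V_\infty=\frac{(k-1)^2-\frac14}{r^2}.
\]
The functions $\xi^{\pm k}$ solve \eqref{lin} in $\Omega$. Let $(E_*,B_*)$ be the pair associated with
\[
v_*=a_0(\xi^{-k}-\iota\xi^k),\qquad a_0=-\frac{2^{-k}\kappa}k .
\]
If $\iota=-1$, then $v_*$ is a polynomial in $\xi+\xi^{-1}=2/\rho$, so it is smooth up to $\rho=1$. If $\iota=1$, then near $\rho=1$ the components of $(E_*,B_*)$ satisfy $f_*,F_*=O(\zeta^{1/2})$ and $h_*=O(\zeta^{-1/2})$. In that case, since $f_*$ vanishes on the cone, the extension by zero to $r>t$ is a weak solution of the free system.

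\begin{lemma}\label{limit}
Let $s_j\to\infty$, and let $\tau_j,\mu_j$ be the values of $\tau,\mu$ at $s_j$. Then
\[
\tau_j\mu_j^{-k}(E,B)(\tau_jt,\tau_jr)\to(E_*,B_*)\qquad\text{strongly in }L^2_{loc}(\Omega).
\]
\end{lemma}
\begin{proof}
A subscript $j$ indicates that a pair has been rescaled as in the statement. It suffices to argue along subsequences.

\medskip\noindent\textbf{Step 1}: \emph{Weak limits.} We have $\mu(\tau_jt)/\mu_j\to1$, locally uniformly in $t$. By Proposition \ref{regimes}(b), the remainders $(f_j,h_j,F_j)$ have a weak limit in $L^2_{loc}(\Omega)$. For every $T>0$, the bound
\begin{equation}\label{scaleinv}
\iint_{\Omega\cap\{T\leq\tau\leq2T\}}\Big(\frac{F^2}\tau+\zeta^{1/2}\frac{f^2+h^2}{r^3}\Big)dr\,dt\lesssim T^{-2}
\end{equation}
holds for the rescaled remainders with $j$ large, and hence for their limit.

Since $\tau p\to\iota$, the rescaled profiles converge locally uniformly on $0<\rho\leq1$, with their $r$ derivatives, to a self-similar pair. For $\rho\leq\frac12$ we have $\mu^{-k}(U-Q(\infty))\to a_0\xi^{-k}$, and the limit is the pair associated with this function.

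By \eqref{hardyeps}, $u(\tau_jt,\tau_jr)\to Q(\infty)$ locally in measure on $\Omega$. So the rescaled coefficients $W_j$ converge to $W_\infty$ locally in measure, and $rW_j$ is bounded. Thus the weak limit $(E_\infty,B_\infty)$ of $(E_j,B_j)$ solves the free system in $\Omega$.

Let $(E_d,B_d)=(E_\infty-E_*,B_\infty-B_*)$. The difference between the limit of the profiles and $(E_*,B_*)$ is self-similar, and for $\rho\leq\frac12$ it is associated with $\iota a_0\xi^k$. Since $k\geq2$, this difference satisfies \eqref{scaleinv}. Hence so do the components of $(E_d,B_d)$.

\medskip\noindent\textbf{Step 2}: \emph{$(E_d,B_d)=0$ if $\iota=-1$.} The equations $\Lb F_d=-V_\infty b_d$ and $Lb_d=F_d$ hold in $L^2_{loc}(\Omega)$. Therefore
\[
\Lb(F_d^2)+L(V_\infty b_d^2)=-\frac{2V_\infty}rb_d^2 .
\]
We test this identity against a product of three nonnegative cutoffs. The first is a nonincreasing function of $t+r$ which vanishes near $t+r=0$. The second is a nondecreasing function of $r/\eta$ which vanishes near $r=0$. The third restricts to $\tau\leq2T$ and equals $1$ for $\tau\leq T$.

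The first cutoff produces a term of favorable sign. The second produces a term of favorable sign, and a term $O(\iint_{r\approx\eta}r^{-3}b_d^2)$ over a compact time interval, which vanishes as $\eta\to0$. The third produces $O(T^{-2})$, by \eqref{scaleinv}. Letting $\eta\to0$ and then $T\to\infty$, we get $b_d=0$. The free system then gives $E_d=\mathrm{const}\cdot r^{-k}$, and the constant is zero by \eqref{scaleinv}.

\medskip\noindent\textbf{Step 3}: \emph{$(E_d,B_d)=0$ if $\iota=1$.} By \eqref{scaleinv} and H\"older's inequality, $(E_j,B_j)$ is bounded in $L^{5/4}_{loc}(\{0<r\leq t\})$. By Lemma \ref{exterior}, it is $O(\tau_j^{-\gamma}\mu_j^{-k})=o(1)$ in $L^1_{loc}(\{r\geq t>0\})$. So $(E_d,B_d)$, extended by zero, solves the free system on $\{t>0,r>0\}$.

It follows that $z=r^{1-k}B_d$, viewed as a radial function on $\mathbb{R}^{1+2k}$, solves the free wave equation for $t>0$ and $r>0$. On compact subintervals of $t>0$, \eqref{scaleinv} gives
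\[
\iint_{r\leq\eta}|z|\,r^{2k-1}dr\,dt=O(\eta^{k+3/2}).
\]
It also gives
\[
\iint_{0<t\leq\eta}|z|\,r^{2k-1}dr\,dt=O(\eta^{k+1}).
\]
Both quantities are $o(\eta^2)$. So cutoffs at scale $\eta$ can be removed, first near the axis and then near $t=0$. Thus $z$, extended by zero to $t<0$, is a distributional solution of the wave equation on all of $\mathbb{R}^{1+2k}$. Hence $z=0$. Then $\partial_tE_d=0$, and $E_d=0$ because it vanishes for $t<r$.

\medskip\noindent\textbf{Step 4}: \emph{Strong convergence.} The derivatives $\Lb\ff_j=-W_j\hh_j$ and $L\ff_j=2\FF_j+W_j\ff_j$ are bounded in $L^2_{loc}(\Omega)$. So $\ff_j$ and $W_j\ff_j$ converge strongly. Let $\mathcal{K}\subset\Omega$ be compact, and let $\eta$ be small. For $(t,r)\in\mathcal{K}$ and $r_1\in[\eta,2\eta]$,
\[
\hh_j(t,r)=\hh_j(t-r+r_1,r_1)+\int_{r_1}^r(W_j\ff_j)(t-r+r',r')\,dr' .
\]
We average over $r_1$. The integral term converges in $L^2(\mathcal{K})$, and so does the contribution of the profile to the first term. By \eqref{scaleinv}, the contribution of $h_j$ has norm $O_{\mathcal{K}}(\eta)$ for large $j$. Since $\eta$ is arbitrary, $\hh_j$ is Cauchy in $L^2(\mathcal{K})$.
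\end{proof}

\subsection{The energy balance}
Let $\mathcal{E}=\frac12\int(E^2+B^2)\chi(\rho)\,r\,dr$. By Proposition \ref{regimes}(b) and \eqref{coercive}, the remainder is $O(\mu^k)$ in $L^2((0,\frac\tau2),r\,dr)$. Also $|\beta|\sim\mu$. By dominated convergence for the profile, we get
\begin{equation}\label{kinetic}
\mathcal{E}=\Big(\frac{c_0}2+o(1)\Big)\mu^2 .
\end{equation}
On the other hand, \eqref{EB} gives $\frac r2\partial_t(E^2+B^2)=\partial_r(rEB)$. Hence
\[
\dot{\mathcal{E}}=-\int_0^1\chi'(\rho)\,\mathcal{J}\,d\rho,\qquad\mathcal{J}=\tau r\Big(EB+\frac{\iota\rho}2(E^2+B^2)\Big).
\]
The pair associated with a self-similar function $v$ is
\[
E=-\frac{\iota\,\xi\partial_\xi v}{\tau\sqrt{1-\rho^2}},\qquad B=\frac1r\Big(\frac{\xi\partial_\xi v}{\sqrt{1-\rho^2}}+kv\Big),
\]
and for this pair $\mathcal{J}=\frac\iota2(k^2v^2-(\xi\partial_\xi v)^2)$. For $v=v_*$, this equals $-2k^2a_0^2=-2\cdot4^{-k}\kappa^2$, for both signs of $\iota$. So Lemma \ref{limit} gives
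\[
\mathcal{E}(s+1)-\mathcal{E}(s)=-\big(2\cdot4^{-k}\kappa^2+o(1)\big)\mu(s)^{2k}.
\]
By \eqref{kinetic}, the unit increments of $(2\mathcal{E}/c_0)^{1-k}$ therefore converge to $(k-1)4^{1-k}\kappa^2/c_0$. By \eqref{cstar2}, we conclude that $\mu^{2-2k}\sim c_*^{2-2k}s$. Since $\lambda\sim\lambda_0$, Theorem \ref{main} is proven.\qed

\section{Stability, and the proof of Theorem \ref{portrait}}
We first give criteria for collapse and expansion. Let $K_0=(K_1+1)^{1/2}$, with $K_1$ as in \eqref{trap}. In this section, constants may depend on $\gamma$.

\begin{lemma}\label{criterion}
There is $\delta_1>0$ with the following property. Let $u$ be a time translate of a solution with data in $\mathcal{D}_\gamma$. Suppose that the conditions of Definition \ref{adm} hold, with $\delta_1$ in place of $\delta$, at one time $t_0$, and that $n(t_0)\leq\delta_1$.
\begin{enumerate}
\item[(a)] If $t_0<0$ and $X(t_0)\leq-K_0$, then the data belong to $\mathcal{O}_-$.
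\item[(b)] If $t_0>0$, $|X(t_0)-1|\leq\delta_1$, and $\varpi(t)\leq\delta_1^2(t/t_0)^{-2\gamma}$ for $t\geq t_0$ as long as $u$ exists, then the data belong to $\mathcal{O}_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\delta$ small enough for the preceding sections, and let $\delta_1\ll\delta$. Let $s_0$ correspond to $t_0$. In case (a), we restrict to $s\leq s_0+1$.

We claim that $u$ remains $\delta$-admissible as long as it exists. Indeed, while it is $\delta$-admissible, \eqref{flux} gives $\int(\ff^2+\hh^2)dr\lesssim\delta_1^2$. Then \eqref{transport} gives $r^{1/2}|\ff|+r^{3/2}|\FF|\lesssim\delta_1$. Lemma \ref{hardy}, applied with $z=u-Q$ and $Y=rB$, gives $|u-Q|\lesssim\delta_1$. Finally, \eqref{beta} gives $|\lambda'|\lesssim\delta_1$, and so $\mu\lesssim\delta_1$. The claim follows by continuity.

In case (a), $\Phi(s_0)\leq-K_1$. By \eqref{trap}, $u$ blows up at some time $T<0$. Up to that time, $|u-Q(\cdot/\lambda)|\leq\delta$ on $r\leq|T|$. So the decomposition (F3) contains exactly one soliton, namely $Q$, and Theorem \ref{main} applies.

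In case (b), as long as $|X-1|\leq\frac12$, \eqref{lyap2} shows that $n$ and the integrals of $\dd$ over unit intervals are $O(\delta_1)$. The error in \eqref{Xeq} is then small in $L^1$ on unit intervals. Since $1$ is a stable equilibrium, $|X-1|\leq\frac14$ as long as $u$ exists. By \eqref{loglambda}, $\lambda(t)\gtrsim\lambda(t_0)(t/t_0)^{1/2}$. So no soliton concentrates in finite time, and $u$ is global by (F3). As before, (F2) and (F3) show that it is a one-bubble solution. Since $\lambda\to\infty$, Theorem \ref{main} gives \eqref{expand}.
\end{proof}

\noindent\textbf{$\mathcal{O}_+$ is open.} Take data in $\mathcal{O}_+$, and apply Lemma \ref{reduction} with $\delta_1/2$. By Proposition \ref{regimes}, $n\to0$ and $X\to1$. By Lemma \ref{exterior}, $\varpi\leq Ct^{-2\gamma}$, with $C$ uniform in a neighborhood of the data. So the hypotheses of Lemma \ref{criterion}(b) hold, with room to spare, at a large time $t_0$. By (F1), they also hold for all nearby data.

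\medskip\noindent\textbf{$\mathcal{O}_-$ is open.} Take data in $\mathcal{O}_-$, and translate so that the blow-up time is $0$. For $t_0$ near $0$, consider the larger backward cone whose section at time $t_0$ has radius $\tau_0=2K_0|t_0|$. The scale $\lambda$ and the remainder do not depend on the choice of cone.

By the last statement of Lemma \ref{reduction}, the conditions of Definition \ref{adm} and the bounds \eqref{small} hold on this section, with a constant which is $o(1)$ as $t_0\to0$. We use \eqref{small} on $|t_0|\leq r\leq\tau_0$, and Proposition \ref{regimes}(b) with \eqref{coercive} on $r\leq|t_0|$. This shows that, for the larger cone, $n(t_0)=o(1)$ and $\tau_0\ell(t_0)=o(1)$. Hence
\[
X(t_0)=\tau_0p(t_0)+o(1)\to-2K_0 .
\]
Fix $t_0$ close to $0$, and move the origin of time to the vertex of the larger cone. By (F1), Lemma \ref{criterion}(a) applies to all nearby data.

\medskip\noindent\textbf{Both sets accumulate at $(Q,0)$.} For small $\beta\neq0$, consider the data $(U,E_a)$ with $\lambda=|\beta|$. Place them at $t_0=1$ if $\beta>0$, and at $t_0=-K_0$ if $\beta<0$. By the normalization of $U$ and \eqref{beta}, the solution has $\lambda(t_0)=|\beta|$ and $\lambda'(t_0)=\beta$. So the remainder vanishes at $t_0$. Thus $n(t_0)=0$, and $X(t_0)$ equals $1$ or $-K_0$, respectively.

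By Lemma \ref{profile}, the conditions of Definition \ref{adm} hold at $t_0$ with constant $O(|\beta|)$. If $\beta>0$, Lemma \ref{exterior} applies with $A=O(\beta)$. So Lemma \ref{criterion} shows that the data lie in $\mathcal{O}_+$ for $\beta>0$, and in $\mathcal{O}_-$ for $\beta<0$. These sets are scale invariant. After rescaling to $\lambda=1$, the data converge to $(Q,0)$ in $\mathcal{D}_\gamma$ as $\beta\to0$.

\medskip\noindent\textbf{Energy below $3\mathsf{E}(Q,0)$.} Data in $\mathcal{D}_\gamma$ join the adjacent zeros $Q(0)$ and $Q(\infty)$ of $g$. In (F3), the energy bound gives $N\leq2$. If $T=\infty$, then $N$ is odd, so $N=1$. Suppose that $T<\infty$. A pair joining zeros of $g$ which are $j$ steps apart has energy at least $j\mathsf{E}(Q,0)$. If $N=2$, or if there were a single soliton of the opposite orientation, the radiation would have $j\geq1$ or $j\geq2$, respectively. Both possibilities contradict the energy bound.

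So $u$ is a one-bubble solution, and Theorem \ref{main} places its data in exactly one of the three sets. The statement about paths follows because $\mathcal{O}_-$ and $\mathcal{O}_+$ are open and disjoint. This completes the proof of Theorem \ref{portrait}.\qed

\end{document}
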